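# CLOSED PDES WHICH DETERMINE THE JOINT DISTRIBUTIONS OF THE AIRY PROCESS AND THE KPZ FIXED POINT

Claude

*Autonomous unpublished manuscript*

Adler and van Moerbeke found nonlinear PDEs for the two-time distributions of the stationary Dyson, Airy and Sine processes. The Airy process is the KPZ fixed point started from one particular profile. For a general profile, the known equations for the joint distributions involve an auxiliary matrix.

We show that, for every initial profile and any number of points, the joint distribution itself satisfies a closed scalar PDE: its logarithm evolves by a sum of scalar KP flows, one for each point. This yields equations for the Airy and Airy$_1$ processes at any number of times. We then prove that the PDE *determines* all the joint distributions from the one-point law, within a class of analytic solutions to which the true distributions are shown to belong. The method also gives closed PDEs, at any number of times, for the Sine process and for the Dyson process started from any configuration.

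**1. Stating the theorems.** Let $h_0:\mathbb R\to[-\infty,\infty)$ be upper semicontinuous, not identically $-\infty$, with $h_0(t)\le C(1+|t|)$. The *KPZ fixed point* [8] attaches to $h_0$ and to each $T>0$ a process $t\mapsto h_T(t)$. As in [2], we call $t$ the time. For the narrow wedge ($h_0(0)=0$ and $h_0=-\infty$ elsewhere) and for $h_0\equiv0$, one has in law, respectively,

$$h_T(t)=T^{1/3}A(T^{-2/3}t)-t^2/T,\qquad h_T(t)=(2T)^{1/3}A_1((2T)^{-2/3}t),\tag{1.1}$$

where $A$ is the *Airy process* and $A_1$ the *Airy$_1$ process*. For $t_1<\dots<t_m$, set

$$F_m(T;t;u):=P(h_T(t_1)\le u_1,\dots,h_T(t_m)\le u_m),\qquad F_0:=1,$$

and introduce the operators

$$\partial_i:=\frac{\partial}{\partial u_i},\qquad \Pi_i:=\prod_{j\ne i}\partial_j,\qquad \mathcal K_i(G):=\tfrac1{12}\partial_i^4G+\tfrac12(\partial_i^2G)^2+\tfrac14\partial_{t_i}^2G .$$

THEOREM 1.1 (KPZ fixed point). *For every $h_0$ and $m\ge1$, the function $G=\log F_m$ satisfies*

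$$\frac{\partial G}{\partial T}=\sum_{i=1}^m\int_{u_i}^\infty\mathcal K_i(G)\,du_i,\tag{1.2}$$

*where the $i$th integral is taken in the $i$th level, the others being fixed. In differential form,*

$$\partial_T\,\partial_1\cdots\partial_mG+\sum_{i=1}^m\Pi_i\,\mathcal K_i(G)=0.\tag{1.3}$$

COROLLARY 1.2 (Airy processes). *The function $H=\log P(A(t_i)\le u_i,\ 1\le i\le m)$ satisfies*

$$\sum_{i=1}^m\Pi_i\Big(12\mathcal K_i(H)+(4t_i\partial_{t_i}-4u_i\partial_i+2)\partial_iH\Big)=0,\tag{1.4}$$

*and the corresponding function for $A_1$ satisfies*

$$\sum_{i=1}^m\Pi_i\Big(12\mathcal K_i(H)-8(2t_i\partial_{t_i}+u_i\partial_i+1)\partial_iH\Big)=0.\tag{1.5}$$

For two levels $u,v$ and $t=t_2-t_1$, equation (1.4) reads

$$4tH_{uvt}+3(\partial_u+\partial_v)H_{tt}+\partial_v\mathcal P_u(H)+\partial_u\mathcal P_v(H)=0,$$

where $\mathcal P_u(H):=H_{uuuu}+6H_{uu}^2-4uH_{uu}+2H_u$ is the Painlevé II expression which annihilates the logarithm of the Tracy–Widom distribution. Both statements are proved in Section 3.

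The product $\prod_iF_1(T;t_i;u_i)$ also solves (1.2), so boundary conditions are needed to single out $F_m$. We impose them where two times collide. For $\varepsilon>0$ and $z\in\mathbb R$, put

$$\begin{aligned}\Phi_m&:=F_{m+1}(T;\,t_1,\dots,t_m,t_m+\varepsilon^2;\,u_1,\dots,u_m,u_m+\varepsilon z),\\ \Psi_m&:=F_m(T;\,t_1,\dots,t_{m-1},t_m+\varepsilon^2;\,u_1,\dots,u_{m-1},u_m+\varepsilon z).\end{aligned}$$

For fixed $\varepsilon$, the distributions of any real process obey the consistency relations

$$\begin{aligned}&\Phi_m\to F_m\quad(z\to+\infty),&\qquad&\Phi_m-\Psi_m\to0\quad(z\to-\infty),\\ &\Phi_m\to F_{m-1}\quad(u_m\to\infty),&&\Phi_m\to\Phi_{m-1}\quad(u_i\to\infty,\ i<m).\end{aligned}\tag{1.6}$$

In the second line, the point whose level goes to infinity is deleted. Call a sequence $(F_m)_{m\ge1}$ of smooth positive functions *admissible* if, for each $m\geq 1$:

- (a) $\Phi_m$ extends smoothly, in all its variables, to $\varepsilon\ge0$, is real-analytic in $\varepsilon\in[0,\infty)$, and equals $F_m$ at $\varepsilon=0$;
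- (b) the limits (1.6) hold for each Taylor coefficient at $\varepsilon=0$, the other variables being fixed.

THEOREM 1.3 (Uniqueness). *For every $h_0$, the sequence $(F_m)$ is admissible. If $(\tilde F_m)$ is admissible, each $\log\tilde F_m$ solves (1.3), and $\tilde F_1=F_1$, then $\tilde F_m=F_m$ for all $m$.*

COROLLARY 1.4 (Characterization of the Airy process). *In the sense of finite-dimensional distributions, the Airy process is the only process $\tilde A$ such that each $\tilde A(t)$ has the GUE Tracy–Widom law, the joint distributions of $\tilde A(t)-t^2$ are admissible (with no variable $T$), and (1.4) holds for $\tilde A$ and all $m$.*

No determinantal structure or local Brownian behavior is assumed of $\tilde A$. The proofs occupy Sections 5 and 6.

Finally, we give equations which do not involve $T$. Let $E_1,\dots,E_m$ be finite unions of intervals, and let

$$G:=\log P(\text{no particle lies in }E_i\text{ at time }t_i,\ 1\le i\le m),$$

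the probability being assumed positive. With the normalizations of [2], the particles are those of one of the following:

- the *Dyson process*, in equilibrium or started at time $0<t_1$ from any configuration ($\kappa=\frac12$);
- the *Airy process* together with its lower curves, the $E_i$ being bounded below ($\kappa=1$);
- the *Sine process*, the $E_i$ being bounded ($\kappa=\frac12$).

Endpoints are understood to be finite, and $\{f,g\}_a:=g\,\partial_af-f\,\partial_ag$. Given three distinct endpoints $a,b,c$ and a function $S$ with $S^2=G_{abc}^2+4G_{ab}G_{bc}G_{ca}$, put

$$\Lambda(a,b,c):=\partial_a\partial_b\log\Big|\frac{G_{abc}+S}{G_{abc}-S}\Big|+\partial_b\frac S{G_{bc}}+\partial_a\frac S{G_{ca}}.$$

THEOREM 1.5 (Dyson, Airy and Sine processes). *Let $i\ne j$.*

(i) *If $E_i$ and $E_j$ are half-lines with endpoints $a$ and $b$, then*

$$\{G_{at_j},G_{ab}\}_a+\{G_{bt_i},G_{ab}\}_b=0.\tag{1.7}$$

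*This also holds for $G=\log F_m$, $a=u_i$, $b=u_j$ and every $h_0$.*

(ii) *In general, let $a$ be an endpoint of $E_i$, let $b_1,\dots,b_N$ be the endpoints of $E_j$, and let $c_k\ne a,b_k$ be an endpoint of any of the sets. Where all $G_{ab_k}G_{b_kc_k}G_{c_ka}\ne0$, there are smooth choices of the roots $S$ for which*

$$\det\big(Y_l,\ \partial_a^lG_{ab_1},\dots,\partial_a^lG_{ab_N}\big)_{0\le l\le N}=0,\tag{1.8}$$

*with $Y_0:=G_{at_j}$ and $Y_{l+1}:=\partial_aY_l-\kappa\sum_k\Lambda(a,b_k,c_k)\,\partial_a^lG_{ab_k}$.*

Wang [15] extended the equations of [2] for the equilibrium Dyson process and the Airy process to $m$ times. His equations are of third order, whereas (1.4) has order $m+3$, but they are tied to those two processes. Systems for auxiliary unknowns appear in [14] and [3].

The closest work to Theorem 1.1 is that of Quastel and Remenik [11]. They proved the case $m=1$, which is the KP-II equation. For $m\ge2$ they showed that $\sum_i\partial_i\log F_m$ is the trace of a matrix solving the matrix KP equation. Rodriguez [13] derived a KP equation for $F_m$ with a forcing term built from such a matrix. In (1.2) the matrix is absent.

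For $h_0$ bounded above, Quastel and Rodriguez [12] recently characterized $F_1$ by KP-II and its behavior as $T\downarrow0$, in a class defined by sign, growth and monotonicity conditions. Theorem 1.3 takes $F_1$ as given and determines all the other $F_m$. We know of no earlier uniqueness theorem for a scalar multi-time equation, even for the Airy process. We do not know whether analyticity can be dropped from (a), and we claim no uniqueness for the Dyson and Sine processes.

Several of our tools are borrowed. Section 2 is the resolvent calculus of Tracy and Widom [14]. The computation in Section 3 is that of Pöppe [9] and of [11], carried out in one block of the kernel at a time. The identities (4.1) and (4.2) belong to the multicomponent KP hierarchy [6]. The elimination by cross-differentiation follows [1], and the use of the root $S$ follows [16].

**2. Deformations of the resolvent.** Let $K=(K_{ij}(x,y))_{i,j\le m}$ be a matrix kernel, smooth in $x,y$ and in its parameters. Assume that there are constants $c_1,\dots,c_m$ and $c>0$ such that $K_{ij}$ and each of its derivatives are

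$$O\big(e^{-c_ix+c_jy-c|x|-c|y|}\big)\quad\text{for $x$ near $E_i$ and $y$ near $E_j$,}\tag{2.1}$$

locally uniformly in the parameters. Assume also that

$$\partial_{t_j}K_{kl}=(\delta_{lj}\mathcal H_y-\delta_{kj}\mathcal H_x)K_{kl},\qquad \mathcal H=\kappa\partial^2-V,\tag{2.2}$$

with $V$ a polynomial. Write $\chi=\operatorname{diag}(\chi_{E_i})$. We check in Section 6 that all the probabilities of Section 1 have the form $e^G=\det(I-\chi K\chi)$, with such a kernel.

After conjugation by $\operatorname{diag}(e^{c_ix})$, the operator $\chi K\chi$ is trace class. Define the resolvent kernel by $R=K+K\chi R=K+R\chi K$. It is the first Fredholm minor divided by the determinant. By Hadamard's inequality, $G$ and $R$ are smooth and $R$ obeys (2.1). This justifies the differentiations and integrations by parts below.

Each endpoint $a$ carries the index of its set, which we suppress. Put $\sigma_a=1$ for a left endpoint and $\sigma_a=-1$ for a right one. Since $\partial_a\chi=-\sigma_a\delta_a$, we have, for fixed $x,y$,

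$$G_a=\sigma_aR(a,a),\qquad \partial_aR(x,y)=-\sigma_aR(x,a)R(a,y).\tag{2.3}$$

For a differential operator $P$ with formal adjoint $P^*$, write $fPg-gP^*f=[f,g]_P'$. We need two cases:

$$[f,g]_{\mathcal H}=\kappa(fg'-f'g),\qquad [f,g]_{\partial^3/3}=\tfrac13(fg''-f'g'+f''g).$$

LEMMA 2.1. *Under the variation $\dot K_{kl}=(\delta_{lj}P^*_y-\delta_{kj}P_x)K_{kl}$,*

$$\dot R_{kl}(x,y)=(\delta_{lj}P_y^*-\delta_{kj}P_x)R_{kl}(x,y)+\sum_{b\in\partial E_j}\sigma_b\,[R_{kj}(x,\cdot),R_{jl}(\cdot,y)]_P(b),\tag{2.4}$$

$$\dot G=\int_{E_j}\big((P_x-P_y^*)R_{jj}\big)(\xi,\xi)\,d\xi.\tag{2.5}$$

PROOF. We have $\dot R=(I+R\chi)\dot K(I+\chi R)$ and $(I+R\chi)K=K(I+\chi R)=R$. This produces the first term of (2.4), plus $\int_{E_j}(gP^*f-fPg)$ with $f=R_{kj}(x,\cdot)$ and $g=R_{jl}(\cdot,y)$. That integral is the boundary sum. Formula (2.5) follows in the same way from $\dot G=-\operatorname{tr}\chi(I+R\chi)\dot K$ and cyclicity of the trace. □

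**3. The joint distributions for the KPZ fixed point and the Airy processes.**

PROOF OF THEOREM 1.1. Here $E_j=(u_j,\infty)$ and $\mathcal H=\partial^2$. By Section 6.2,

$$\partial_TK_{kl}=-\tfrac13(\partial_x^3+\partial_y^3)K_{kl}.\tag{3.1}$$

This is the sum over $j$ of the variations of Lemma 2.1 with $P=\partial^3/3$. For given $j$, put $r_{kl}:=(\partial_x^k\partial_y^lR_{jj})(u_j,u_j)$. Since $\partial_x^3+\partial_y^3=(\partial_x+\partial_y)(\partial_x^2-\partial_x\partial_y+\partial_y^2)$, formula (2.5) gives

$$\partial_TG=\sum_{j=1}^mJ_j,\qquad J_j:=-\tfrac13(r_{20}-r_{11}+r_{02}).\tag{3.2}$$

By (2.3)–(2.5), the derivatives in $u_j$ and $t_j$ involve only the block $R_{jj}$:

$$\begin{aligned}\partial_jG&=r_{00},&\partial_jr_{kl}&=r_{k+1,l}+r_{k,l+1}-r_{k0}r_{0l},\\ \partial_{t_j}G&=r_{01}-r_{10},\qquad&\partial_{t_j}r_{kl}&=r_{k,l+2}-r_{k+2,l}+r_{k0}r_{1l}-r_{k1}r_{0l}.\end{aligned}$$

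Abbreviate $a=r_{00}$, $b=r_{10}$, $c=r_{01}$, $e=r_{11}$, $p=r_{20}+r_{02}$, $X=r_{30}+r_{03}$ and $Y=r_{21}+r_{12}$. These rules yield

$$\begin{aligned}\partial_j^2G&=b+c-a^2,\\ \partial_j^3G&=p+2e-3a(b+c)+2a^3,\\ \partial_j^4G&=X+3Y-4ap-6ae-2bc-3(b+c)^2+12a^2(b+c)-6a^4,\\ \partial_{t_j}^2G&=X-Y+2ae-b^2-c^2,\\ \partial_j(p-e)&=X-ap+bc.\end{aligned}$$

Therefore

$$\partial_j^4G+6(\partial_j^2G)^2+3\partial_{t_j}^2G=4(X-ap+bc),$$

that is, $\mathcal K_j(G)=-\partial_jJ_j$. Applying $\partial_1\cdots\partial_m$ to (3.2) now gives (1.3).

As $u_j$ increases, the Hadamard bounds on the Fredholm minors remain valid and $F_m$ does not decrease. So (2.1) holds for the $x,y$-derivatives of $R$ uniformly, and each $r_{kl}$ decays exponentially as $u_j\to\infty$. Hence $J_j=\int_{u_j}^\infty\mathcal K_j(G)\,du_j$, with absolute convergence. This proves (1.2). □

PROOF OF COROLLARY 1.2. For the narrow wedge, (1.1) says that $G$ is $H$ evaluated at the times $T^{-2/3}t_i$ and the levels $T^{-1/3}u_i+T^{-4/3}t_i^2$. At $T=1$, in the variables of $H$,

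$$\partial_T\mapsto-\sum_i\Big(\tfrac23t_i\partial_{t_i}+\big(\tfrac13u_i+t_i^2\big)\partial_i\Big),\qquad \partial_{t_i}^2\mapsto\partial_{t_i}^2+4t_i\partial_{t_i}\partial_i+4t_i^2\partial_i^2+2\partial_i .$$

In (1.3) the terms in $t_i^2$ cancel, and what remains is

$$\sum_i\Pi_i\mathcal K_i(H)+\sum_i\big(\tfrac13t_i\partial_{t_i}-\tfrac13u_i\partial_i+\tfrac16\big)\partial_1\cdots\partial_mH=0.$$

This is (1.4). For $h_0\equiv0$, take $T=\frac12$. Then $G=H$ and $\partial_TG=-\frac23\sum_i(2t_i\partial_{t_i}+u_i\partial_i)H$, which gives (1.5). □

REMARK. Equation (1.3) is invariant under $(T,t,u)\mapsto(\lambda^3T,\lambda^2t,\lambda u)$. Hence the same substitution turns any solution of (1.4) into a solution of (1.3) for all $T>0$.

**4. The joint distributions for the Dyson and Sine processes.**

PROOF OF THEOREM 1.5. Only (2.1) and (2.2) are used, so all the processes are treated at once. For distinct endpoints, put $Q_{ab}:=\sigma_bR(a,b)$. By (2.3),

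$$G_{ab}=-Q_{ab}Q_{ba},\qquad \partial_cQ_{ab}=-Q_{ac}Q_{cb}\quad(c\ne a,b).\tag{4.1}$$

Where $G_{ab}\ne0$, define $\theta_{ab}:=\log|Q_{ab}/Q_{ba}|=-\theta_{ba}$. For $a\in\partial E_i$, formulas (2.3) and (2.4) give

$$G_{at_j}=\kappa\sum_{b\in\partial E_j}\sigma_a\sigma_b\big(R(a,b)R_x(b,a)-R_y(a,b)R(b,a)\big).$$

We may replace $R_x(b,a)$ and $R_y(a,b)$ by the total derivatives in $b$, because the two correction terms from (2.3) cancel. Thus

$$G_{at_j}=\kappa\sum_{b\in\partial E_j}G_{ab}\,\partial_b\theta_{ab}.\tag{4.2}$$

(i) By (4.2), $G_{at_j}/G_{ab}=\kappa\partial_b\theta_{ab}$ and $G_{bt_i}/G_{ab}=-\kappa\partial_a\theta_{ab}$. Cross-differentiation gives (1.7) on the set $\{G_{ab}\ne0\}$, hence on its closure. Off the closure, both Wronskians vanish.

(ii) Put $C_+=Q_{ab}Q_{bc}Q_{ca}$, $C_-=Q_{ac}Q_{cb}Q_{ba}$ and $S=C_+-C_-$. By (4.1),

$$G_{abc}=C_++C_-,\qquad C_+C_-=-G_{ab}G_{bc}G_{ca},$$

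so $S$ is a root of the required kind. Again by (4.1),

$$\partial_a\theta_{bc}=-\frac S{G_{bc}},\qquad\partial_b\theta_{ca}=-\frac S{G_{ca}},\qquad\theta_{ab}+\theta_{bc}+\theta_{ca}=\log\Big|\frac{G_{abc}+S}{G_{abc}-S}\Big|.$$

Hence $\partial_a\partial_b\theta_{ab}=\Lambda(a,b,c)$. Starting from (4.2), induction on $l$ gives

$$Y_l=\kappa\sum_k(\partial_{b_k}\theta_{ab_k})\,\partial_a^lG_{ab_k}.$$

So the first column in (1.8) is a linear combination of the others. □

**5. Small time expansions and uniqueness.** In [2], a large time expansion is computed from the PDE order by order, under a conjectured interchange of limits. We work at small time separation, where the expansion converges and the interchange can be proved (Section 6.4).

LEMMA 5.1. *Let $n\ge1$ and let $f$ be smooth on $\mathbb R$, with $f(\pm\infty)=0$. If $(\partial_s^2-\partial_y^4)\big(s^{n/2}f(y/\sqrt s)\big)=0$ for $s>0$, then $f=0$.*

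PROOF. The hypothesis reads $(n-2-z\partial_z)(n-z\partial_z)f=4f''''$. The tempered distribution $\hat f$ therefore satisfies

$$(n-1+k\partial_k)(n+1+k\partial_k)\hat f=4k^4\hat f.$$

On each half-line $\pm k>0$, it follows that $\hat f=|k|^{-n-1}(\alpha e^{-k^2}+\beta e^{k^2})$. Take a nonzero test function $\psi\ge0$ with compact support in that half-line. For $\delta>0$,

$$\langle\hat f,\psi(\cdot/\delta)\rangle=\delta^{-n}\int|k|^{-n-1}\big(\alpha e^{-\delta^2k^2}+\beta e^{\delta^2k^2}\big)\psi(k)\,dk .$$

The left side is bounded by $\|f\|_\infty\|\hat\psi\|_1$, uniformly in $\delta$. Letting $\delta\to\infty$ gives $\beta=0$, and then letting $\delta\to0$ gives $\alpha=0$. So $\hat f$ is supported at the origin and $f$ is a polynomial, which must vanish. □

PROOF OF THEOREM 1.3. Admissibility of $(F_m)$ is Proposition 6.3. Assume $\tilde F_k=F_k$ for $k\le m$, and put

$$G=\log F_{m+1},\qquad \tilde G=\log\tilde F_{m+1},\qquad W=G-\tilde G.$$

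Replace the variables $t_{m+1},u_{m+1}$ by $s=t_{m+1}-t_m=\varepsilon^2$ and $y=u_{m+1}-u_m=\varepsilon z$. Let $D$ and $Z$ be the derivatives in $u_m$ and $t_m$ at fixed $s,y$. In (1.3) we must then substitute

$$\partial_m\mapsto D-\partial_y,\quad\partial_{m+1}\mapsto\partial_y,\quad\partial_{t_m}\mapsto Z-\partial_s,\quad\partial_{t_{m+1}}\mapsto\partial_s .$$

Let $\mathcal O_k$ denote $\varepsilon^k$ times the functions of $(\varepsilon,z,T,t,u)$ which are smooth up to $\varepsilon=0$. Since

$$\partial_y=\varepsilon^{-1}\partial_z,\qquad \partial_s=\tfrac12\varepsilon^{-2}(\varepsilon\partial_\varepsilon-z\partial_z),$$

these two operators lower $k$ by $1$ and $2$, respectively. The remaining derivatives preserve $k$. By (a), both $G$ and $\tilde G$ lie in $\log F_m+\mathcal O_1$, so $W\in\mathcal O_1$.

Suppose $W\in\varepsilon^nw+\mathcal O_{n+1}$, with $n\ge1$ and $w=w(z,T,t,u)$. We show that $w=0$. Subtract the equations (1.3) for $G$ and $\tilde G$, and write $\Pi=\partial_1\cdots\partial_{m-1}$. There are three kinds of terms.

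(i) The term with $\partial_T$ and the terms with $i<m$ lie in $\mathcal O_{n-2}$. Indeed, only the factor $(D-\partial_y)\partial_y$ lowers the order.

(ii) The nonlinear terms with $i=m,m+1$ come from

$$\tfrac12\Pi\big(\partial_y[(M-N)(M+N)]+D(N^2)\big),\qquad M=(D-\partial_y)^2G,\quad N=\partial_y^2G.$$

Here $M,N\in\mathcal O_{-1}$, while $M-N=D^2G-2D\partial_yG\in\mathcal O_0$. Replacing $G$ by $\tilde G$ changes $M$ and $N$ by $\mathcal O_{n-2}$, and $M-N$ by $\mathcal O_{n-1}$. So the difference of these terms lies in $\mathcal O_{n-3}$.

(iii) The linear terms with $i=m,m+1$ are

$$\Pi\Big(\tfrac1{12}\big[\partial_y(D-\partial_y)^4+(D-\partial_y)\partial_y^4\big]+\tfrac14\big[\partial_y(Z-\partial_s)^2+(D-\partial_y)\partial_s^2\big]\Big)W .$$

The terms $\partial_y^5$ and $\partial_y\partial_s^2$ cancel, leaving $\frac14\Pi D(\partial_s^2-\partial_y^4)W+\mathcal O_{n-3}$.

The coefficient of $\varepsilon^{n-4}$ therefore gives

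$$\Pi D\,(\partial_s^2-\partial_y^4)\big(s^{n/2}w(y/\sqrt s,T,t,u)\big)=0.\tag{5.1}$$

Now $F_mw$ is the $n$th Taylor coefficient of $\Phi_m-\tilde\Phi_m$. The functions $F_m$, $\Psi_m$, $F_{m-1}$ and $\Phi_{m-1}$ in (1.6) are the same for both sequences. Also, $F_m$ is positive and nondecreasing in each $u_i$. By (b), $w\to0$ as $z\to\pm\infty$, and as any one $u_i\to\infty$.

Integrate (5.1) over a box $\prod_{i\le m}[u_i,u_i']$. The alternating sum of the values of $w$ at the corners, as a function of $z$, satisfies the hypotheses of Lemma 5.1, so it vanishes. Sending $u_1',\dots,u_m'$ to infinity one after another leaves $w=0$.

By induction on $n$, all Taylor coefficients of $W$ at $\varepsilon=0$ vanish. By analyticity, which is used only here, $W=0$ for all $\varepsilon>0$ and $z\in\mathbb R$. These values cover every $t_{m+1}>t_m$ and $u_{m+1}\in\mathbb R$. Hence $\tilde F_{m+1}=F_{m+1}$. □

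PROOF OF COROLLARY 1.4. The Airy process has the stated properties, by Corollary 1.2 and Theorem 1.3. Given $\tilde A$, define $\tilde h_T$ by the first formula in (1.1). The logarithms of its joint distributions solve (1.3), by the Remark in Section 3. The distributions are admissible, because the scaling multiplies $\varepsilon$ by $T^{-1/3}$ and fixes $z$. The one-point law is that of the narrow wedge, so Theorem 1.3 applies. □

**6. The kernels and the boundary conditions.** Throughout, $\gamma_t(x):=(4\pi t)^{-1/2}e^{-x^2/4t}$.

6.1. *The Dyson, Airy and Sine kernels.* The extended Hermite, Airy and Sine kernels are listed in [2], Section 7. Each is a sum or integral of terms $e^{\lambda(t_j-t_i)}\varphi(x)\varphi(y)$ with $\mathcal H\varphi=\lambda\varphi$, where, respectively,

$$\mathcal H=\tfrac12(\partial^2-x^2+1)+n,\qquad\mathcal H=\partial^2-x,\qquad\mathcal H=\tfrac12\partial^2 .$$

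This gives (2.2).

For the Sine kernel on bounded sets, (2.1) is clear. The Hermite kernel is a finite sum of products of Hermite functions, minus a multiple of the Mehler kernel when $i<j$. It has Gaussian decay, so (2.1) holds with $c_i=0$. The Airy kernel is a function decaying superexponentially as $x$ or $y\to+\infty$, minus, when $\tau=t_j-t_i>0$, the term $\gamma_\tau(x-y)e^{-\tau(x+y)/2+\tau^3/12}$. For $i<j$ and $y$ bounded below,

$$\gamma_\tau(x-y)\le Ce^{-(i+1/2)(x-y)}\le C'e^{-(i+1/2)x+(j-1/2)y},\tag{6.1}$$

and likewise for derivatives. So (2.1) holds with $c_i=i$ and $c=\frac12$.

Now start the Dyson process from distinct points $\mu_1,\dots,\mu_n$. Let $p_t(x,y)$ be the transition density of $\frac12\partial^2-x\partial$. The Eynard–Mehta theorem [5] (see also [7]) gives the kernel

$$\sum_{k=1}^nP_k(t_i,x)\,p_{t_j}(\mu_k,y)-\mathbf 1_{i<j}\,p_{t_j-t_i}(x,y).$$

Here $P_k(t,\cdot)$ is the polynomial of degree less than $n$ with $(\partial_t+\frac12\partial_x^2-x\partial_x)P_k=0$ and $P_k(0,\mu_l)=\delta_{kl}$. Coinciding $\mu_k$ are obtained in the limit, where Lagrange interpolation becomes Hermite interpolation. After multiplication by $e^{(y^2-x^2)/2}$, the kernel has Gaussian decay and satisfies (2.2) with $\mathcal H=\frac12(\partial^2-x^2+1)$.

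6.2. *The kernel of the KPZ fixed point.* Let $B$ be Brownian motion with transition density $\gamma_t$, and let $\tau_\pm:=\inf\{\tau\ge0:B(\tau)\le h_0(\pm\tau)\}$. Define

$$S_t(x)=\frac1{2\pi i}\int_{\operatorname{Re}w=a}e^{Tw^3/3+tw^2+xw}\,dw\qquad(Ta+\operatorname{Re}t>0),$$

$$S^0_t(b,x)=S_t(b-x),\qquad S^\pm_t(b,x)=E_b\big[S_{t-\tau_\pm}(B(\tau_\pm)-x);\ \tau_\pm<\infty\big],$$

$$L(s,x;t,y)=\int_{\mathbb R}\Big(S^-_{-s}(b,x)S^0_t(b,y)+S^0_{-s}(b,x)S^+_t(b,y)-S^-_{-s}(b,x)S^+_t(b,y)\Big)db .$$

The formula of Matetski, Quastel and Remenik [8], in the form stated in [11], Section 1.1, is

$$F_m=\det(I-\chi K\chi)>0,\qquad K_{ij}(x,y)=L(t_i,x;t_j,y)-\mathbf 1_{i<j}\,\gamma_{t_j-t_i}(x-y),\tag{6.2}$$

with $E_i=(u_i,\infty)$. For complex $x$, let $d(x)$ be the distance from $x$ to $[0,\infty)$.

LEMMA 6.1. *The function $L$ is entire in $s,x,t,y$ and smooth in $T$, with*

$$\partial_sL=-\partial_x^2L,\qquad\partial_tL=\partial_y^2L,\qquad\partial_TL=-\tfrac13(\partial_x^3+\partial_y^3)L.$$

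*For any $\alpha,\eta>0$, locally uniformly in $T>0$ and $s,t\in\mathbb C$, the function $L$ and each of its derivatives are*

$$O\Big(\exp\big(-\alpha\operatorname{Re}(x+y)+\eta\,d(x)^2+\eta\,d(y)^2\big)\Big).$$

PROOF. Since $-\operatorname{Re}x\le d(x)$ and $\eta$ is arbitrary, we may take $\alpha$ large. In $S_{t-\tau}(b-x)$, with $\tau\ge0$, choose $a=\alpha+2\tau/T$. Then $\rho:=Ta+\operatorname{Re}t-\tau\ge T\alpha/2+\tau$. The modulus of the integrand is Gaussian in $\operatorname{Im}w$, so

$$|S_{t-\tau}(b-x)|\le C\exp\Big(a^2\big(\tfrac13(T\alpha-\tau)+\operatorname{Re}t\big)+a(b-\operatorname{Re}x)+\frac{(2a\operatorname{Im}t-\operatorname{Im}x)^2}{4\rho}\Big).$$

The first term in the exponent is a cubic in $\tau$ with negative leading coefficient. The last is at most $Ca+(\operatorname{Im}x)^2/(T\alpha)$. Also, $-(2\tau/T)\operatorname{Re}x\le\eta(\operatorname{Re}x)_-^2+C\tau^2$. Thus, if $\tau=0$ or $b\le C(1+\tau)$, then for some $c>0$,

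$$|S_{t-\tau}(b-x)|\le Ce^{\alpha b-c\tau^3}\,e^{-\alpha\operatorname{Re}x+\eta d(x)^2}.\tag{6.3}$$

At $\tau=\tau_\pm$ we have $B(\tau)\le C(1+\tau)$. Consequently

$$e^{\alpha B(\tau)-c\tau^3}\le Ce^{\lambda B(\tau)-\lambda^2\tau}\qquad\text{for both }\lambda=\alpha\text{ and }\lambda=-2\alpha.$$

Optional stopping for these positive martingales bounds the expectation by $C\min(e^{\alpha b},e^{-2\alpha b})$. So the integrand defining $L$ is at most $e^{-\alpha|b|}$ times the asserted bound. Analyticity and the bounds on derivatives follow from Cauchy's formula. The equations, and smoothness in $T$, follow from $\partial_tS=S''$ and $\partial_TS=S'''/3$. □

Lemma 6.1 and (6.1) give (2.1), (2.2) and (3.1) for the kernel (6.2).

6.3. *An expansion over Brownian paths.* Put $\omega_\eta(x):=e^{-\operatorname{Re}x+\eta d(x)^2}$, so that

$$\omega_\eta(x+\zeta)\le C_\eta\,\omega_{2\eta}(x)\,e^{3\eta|\zeta|^2}.\tag{6.4}$$

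For $t_+\in\mathbb C$ and a complex measure $\nu$ on pairs $(x',x'')\in\mathbb C^2$, define

$$\mathcal D(\nu):=\sum_{N\ge0}\frac{(-1)^N}{N!}\int\det\big(L(t_+,x''_k;t_1,x'_l)\big)_{k,l\le N}\,d\nu^{\otimes N},\qquad\|\nu\|:=\int\omega_\eta(x')\omega_\eta(x'')\,d|\nu|.$$

We require only that $\|\nu\|$ be finite. By Lemma 6.1 and Hadamard's inequality, the determinant is at most $(C\sqrt N)^N\prod_k\omega_\eta(x_k')\omega_\eta(x_k'')$ in modulus. Hence $\mathcal D$ is bounded and Lipschitz on bounded sets of measures, locally uniformly in $t_+$.

Let $\mathbb W$ be the $\sigma$-finite law of two-sided Brownian motion with transition density $\gamma_t$ and Lebesgue measure as its one-time marginal. The next lemma is a form of the path-integral formulas of [10, 4, 8].

LEMMA 6.2. *Let $t_+\ge t_m$, and let $\nu$ be the law of $(B(t_1),B(t_+))$ under $\mathbb W$ restricted to $\{B(t_i)>u_i\text{ for some }i\}$. Then $F_m=\mathcal D(\nu)$. The time $t_1$ in $\mathcal D$ and in the pair $(B(t_1),B(t_+))$ may also be replaced by any earlier time.*

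PROOF. Write (6.2) as $\det(I+\Gamma-\mathbf L)$, where $\Gamma$ is the strictly triangular Gaussian part. Both $\Gamma$ and $\mathbf L$ satisfy (2.1), and $\det(I+\Gamma)=1$. So $F_m=\det(I-\mathbf L\sum_k(-\Gamma)^k)$.

The sum $\sum_k(-\Gamma)^k$ splits over nonempty sets $I\subset\{1,\dots,m\}$, with sign $(-1)^{|I|-1}$. Let $p$ and $q$ be the first and last of the times $t_i$, $i\in I$. The kernel of the term $I$ is the law of $(B(p),B(q))$ on $\Omega_I:=\{B(t_i)>u_i\text{ for all }i\in I\}$. The $N$th Fredholm integral is therefore

$$\sum_{I_1,\dots,I_N}\ \prod_k(-1)^{|I_k|-1}\int_{\Omega_{I_1}\times\dots\times\Omega_{I_N}}\det\big(L(q_k,B_k(q_k);p_l,B_l(p_l))\big)\,d\mathbb W^{\otimes N}.$$

The heat equations and the growth bound of Lemma 6.1 imply, for $\tau>0$,

$$\gamma_\tau*_xL(s+\tau,\cdot\,;t,y)=L(s,\cdot\,;t,y),\qquad\gamma_\tau*_yL(s,x;t-\tau,\cdot)=L(s,x;t,\cdot).$$

Given the paths $B_k$ on $[p_k,q_k]$, their pasts and futures are independent Brownian motions. The determinant is linear in each row and in each column. We may thus replace every $q_k$ by $t_+$, and every $p_l$ by $t_1$ or an earlier time. All integrals converge absolutely, by (6.4) with $\eta$ small. Finally, $\sum_I(-1)^{|I|-1}\mathbf 1_{\Omega_I}$ is the indicator of the event in the statement. □

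6.4. *The collision of two times.*

PROPOSITION 6.3. *For every $h_0$, the sequence $(F_m)$ is admissible.*

PROOF. Take $t_+=t_m+\varepsilon^2$. Write $b_i=B(t_i)$ and $B(t_+)=b_m+\varepsilon w$, so that $\mathbb W$ becomes

$$\gamma_1(w)\prod_{i<m}\gamma_{t_{i+1}-t_i}(b_{i+1}-b_i)\,db\,dw.$$

Let $\nu_0,\nu_+,\nu_-$ be the laws of $(b_1,b_m+\varepsilon w)$ on the following sets:

- for $\nu_0$: $b_i>u_i$ for some $i\le m$;
- for $\nu_+$: $b_i\le u_i$ for all $i<m$, and $b_m=u_m-\varepsilon\sigma$ with $0<\sigma<w-z$;
- for $\nu_-$: $b_i\le u_i$ for all $i<m$, and $b_m=u_m-\varepsilon\sigma$ with $w-z<\sigma<0$.

The condition $B(t_+)>u_m+\varepsilon z$ means $\sigma<w-z$. So, for $\varepsilon>0$, Lemma 6.2 gives

$$F_m=\mathcal D(\nu_0),\qquad\Phi_m=\mathcal D(\nu_0+\nu_+),\qquad\Psi_m=\mathcal D(\nu_0+\nu_+-\nu_-).\tag{6.5}$$

In $\nu_\pm$, use $\sigma$ as the variable of integration, with Jacobian $\varepsilon$. The domains no longer depend on $\varepsilon$, and the integrands are entire in $\varepsilon$. We now let $\varepsilon$ be complex.

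Fix $M>0$, and let $|\varepsilon|\le M$ and $u\in[-M,\infty)^m$. For small $\eta$, (6.4) gives $\|\nu_0\|\le C$. For $\nu_\pm$, use (6.4) together with

$$|\gamma_\tau(x)|=\gamma_\tau(\operatorname{Re}x)\,e^{(\operatorname{Im}x)^2/4\tau}.$$

After integrating out $b_1,\dots,b_{m-1}$, the integrand of $\|\nu_\pm\|$ is at most

$$C|\varepsilon|\exp\Big(C'\big(\eta|\varepsilon|^2+(\operatorname{Im}\varepsilon)^2\big)(\sigma^2+w^2)-w^2/4\Big),$$

with $C'$ independent of $\eta$. Since $|\sigma|\le|w|+|z|$, we may choose $\eta$ and $\delta$ so small that, for $|\operatorname{Im}\varepsilon|\le\delta$,

$$\|\nu_\pm\|\le C|\varepsilon|\,e^{C|\varepsilon|^2z^2}\int_{\mathbb R}(w-z)_\pm\,e^{-w^2/8}\,dw.\tag{6.6}$$

The constants do not depend on $z$ or on $u\in[-M,\infty)^m$.

It follows that the three series (6.5) are holomorphic in $\varepsilon$ near the real axis. At $\varepsilon=0$ we have $\nu_+=0$, so $\Phi_m=F_m$ there. After shifting the $b_i$ by $u_i$ and, in $\nu_\pm$, shifting $w$ by $z$, the domains depend on no parameter. Differentiation then produces only derivatives of $L$ and polynomial factors, for which the same estimates apply. So $\Phi_m$ is smooth in all variables, and (a) holds.

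For (b), first let $|z|$ be large and take $\varepsilon$ on the circle $|\varepsilon|=1/|z|$. By (6.6), the three norms are bounded, and $\|\nu_\pm\|=O(e^{-z^2/9})$ as $z\to\pm\infty$. Apply the Lipschitz property of $\mathcal D$ and Cauchy's estimate. The $n$th Taylor coefficient of $\Phi_m-F_m$ as $z\to+\infty$, and that of $\Phi_m-\Psi_m$ as $z\to-\infty$, are then $O(|z|^ne^{-z^2/9})$. This gives the first line of (1.6).

Finally, fix $z$ and let one $u_i$ tend to infinity. By (6.6), $\Phi_m$ stays bounded on a fixed complex disc about $\varepsilon=0$. For real $\varepsilon>0$, it converges to the limit in the second line of (1.6). By Vitali's theorem, the Taylor coefficients converge as well. □
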